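\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{keylemma}[thm]{Key Lemma}
\newtheorem{main}[thm]{Main Theorem}
\newtheorem{maincd}[thm]{Main Theorem on Cohomological Dimension}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainthmcd}{Main Theorem on Cohomological Dimension}
\newtheorem*{corintro}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
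\newcommand{\yy}{\mathfrak{y}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MHM}{MHM}

\begin{document}

\title[Local cohomology and projective dimension]{Local cohomology with support in ideals of\\ small projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an $n$-dimensional regular ring, essentially of finite type over a field of characteristic zero, and let $I$ be an ideal with $\pd R/I\leq c$, where $c\geq2$. In prime characteristic, such a hypothesis forces $H^j_I(R)=0$ for $j>c$. In characteristic zero, ideals of maximal minors have nonzero local cohomology at indices close to $(c-1)\sqrt n$. We prove that $H^j_I(R)=0$ for all $j>4(c-1)n^{1-1/c}$, and deduce a Barth-type theorem for Cohen-Macaulay projective schemes. Both results come from a vanishing theorem for the Hodge filtration on local cohomology in which $n$ does not appear.
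\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}
The aim of this article is to find out how much of the Peskine-Szpiro vanishing theorem survives in characteristic zero. For an ideal $I$ of a regular ring $R$, let $\cd(I)$ be the largest $j$ for which $H^j_I(R)\neq0$. If $R$ has prime characteristic, then $\cd(I)\leq\pd R/I$ \cite[III.4]{PS}. In particular, a Cohen-Macaulay ideal of height $c$ has $\cd(I)=c$.

In characteristic zero, no bound in terms of $c$ alone is possible. The maximal minors of a generic $r\times(r+c-1)$ matrix generate a Cohen-Macaulay ideal $I$ of height $c$ in $n=r(r+c-1)$ variables, and $\cd(I)=r(c-1)+1$ \cite[Remark 3.13]{HL}. Witt \cite{Witt} showed that the nonzero modules occur exactly at the indices $a(c-1)+1$, $1\leq a\leq r$, and that the $a$th one is supported on the matrices of corank at least $a$. Much more is now known about generic determinantal ideals \cite{RWW,RW,LSW}. For $c$ fixed, Witt's examples have $\cd(I)\sim(c-1)\sqrt n$.

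The general upper bounds in the literature are far larger. If $n=\dim R$ and $h$ is the big height of $I$, that is, the largest height of a minimal prime, Faltings \cite{Fal} proved that $\cd(I)\leq n-\lfloor(n-1)/h\rfloor$. For normal $R/I$, Huneke and Lyubeznik \cite{HL} improved this to about $(1-\frac{2}{h+1})n$. Huneke asked for the best bound under Serre's conditions on $R/I$ \cite[Question 2.5]{Hun}; see also \cite[Question 2.13]{WZ}. Varbaro \cite{Var} and Dao and Takagi \cite{DT} showed that $\operatorname{depth}R/I\geq3$ implies $\cd(I)\leq n-3$, and the latter authors deduced that $\cd(I)\leq n-2-\lfloor(n-3)/h\rfloor$ under $(S_3)$. For fixed height, all of these bounds are linear in $n$, even when $R/I$ is Cohen-Macaulay.

\subsection{Main Results}
We show that a bound on the projective dimension saves a power of $n$.

\begin{mainthmcd}[\ref{cdthm}]
Let $R$ be a regular ring of dimension $n$, essentially of finite type over a field of characteristic zero. Let $I$ be a nonzero proper ideal of big height $h$ with $\pd R/I\leq c$, where $c\geq2$, and set $m=\min\{c-1,h\}$. Then
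\[\cd(I)\leq4(c-1)\,n^{m/(m+1)}.\]
In particular, if $I$ is Cohen-Macaulay of height $c$, then $\cd(I)\leq4(c-1)\,n^{1-1/c}$.
\end{mainthmcd}

\noindent By Witt's examples, the exponent is optimal for $c=2$. For $c\geq3$, the optimal exponent lies between $1/2$ and $1-1/c$, and we do not determine it. The condition $(S_2)$ does not suffice for a sublinear bound; see \cite[Example 3.11]{DT}.

One consequence is a version of Barth's theorem \cite{Bar} that needs neither smoothness nor a local complete intersection hypothesis.

\begin{corintro}[\ref{barth}]
Let $X\subseteq\PP^n_\C$ be a Cohen-Macaulay closed subscheme of pure codimension $c\geq2$. Then $H^i(\PP^n,\C)\to H^i(X,\C)$ is an isomorphism for $i\leq n-5c\,n^{1-1/c}$.
\end{corintro}

In place of the Frobenius map we use the Hodge filtration $F_\bullet$ on local cohomology, studied by Musta\c{t}\u{a} and Popa \cite{MP}. The results above follow from a more general theorem, which does not involve the dimension of $R$.

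\begin{mainthm}[\ref{main}]
Let $R$ be a smooth complex algebra, and let $I$, $c$ and $m$ be as above. For all integers $p\geq0$ and $N\geq1$,
\[F_pH^j_I(R)=0\quad\text{if}\quad j>c+(c-1)\Big(\sum_{s=1}^m(N^s-1)+\Big\lfloor\frac pN\Big\rfloor\Big).\]
In particular, for $p\geq1$ we have $F_pH^j_I(R)=0$ if $j>4(c-1)\,p^{m/(m+1)}$.
\end{mainthm}

\noindent The case $N=1$ gives vanishing for $j>c+(c-1)p$. This case also follows from the containment of the Hodge filtration in the Ext filtration, proved in \cite{MP} for $p=0$ and by Chen, Dirks and Olano \cite{CDO} in general. It yields only a linear bound on $\cd(I)$; the gain comes from taking $N$ large.

The idea is suggested by Witt's theorem, in which $I$ vanishes to order $a$ along the support of the $a$th nonzero module. Wherever $I$ vanishes to order $N$, we show that raising the index $j$ by $c-1$ raises the first nonzero Hodge level by $N$. An arbitrary ideal may contain elements of small order. We remove them with differential operators built from Weierstrass division and traces, in the spirit of Noetherian operators and of Hironaka's hypersurfaces of maximal contact. This is possible wherever a certain semicontinuous invariant is constant, and that invariant takes only about $N^m$ values.

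\subsection{Outline}
Section \ref{background} contains what we need about $D$-modules and Hodge modules. Section \ref{prelim} defines the semicontinuous invariant and proves some lemmas from local analytic geometry. In Section \ref{proofmain}, we prove Key Lemma \ref{key} and use it to establish Main Theorem \ref{main}. Section \ref{proofcd} treats cohomological dimension and projective schemes.

\section{$D$-modules and Hodge modules}\label{background}

In this section, $Y$ is a smooth irreducible complex variety of dimension $n$. Points are closed points, and $D$-modules are left modules unless we say otherwise. Our references are \cite{HTT,Sai88,Sai90}.

\begin{defn}[Symbolic power]
For a closed subset $Z\subseteq Y$ with radical ideal $I_Z$, let $I_Z^{(N)}$ be the ideal of functions that vanish to order at least $N$ at every point of $Z$. We use the same notation for analytic germs. Since $I_Z^{(N)}$ is the kernel of the Taylor map to the sheaf of principal parts of order $N-1$ restricted to $Z$, its formation commutes with analytification.
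\end{defn}

\begin{rem}[Properties of mixed Hodge modules]\label{facts}
An object $M\in D^b\MHM(Y)$ has an underlying filtered complex of $\DD_Y$-modules. We use the following standard facts.
\begin{enumerate}
\item The complex is strict, so that $\HH^q(F_pM)=F_p\HH^q(M)$.
\item If the cohomology of $M$ is supported on $Z$, then $M$ is represented by a bounded complex of Hodge modules supported on $Z$ \cite[(4.2.10)]{Sai90}. Every Hodge module $L$ supported on $Z$ satisfies $I_ZF_pL\subseteq F_{p-1}L$ \cite[Lemma 3.2.6]{Sai88}.
\item Let $u\colon U\to Y$ be an open embedding. If $F_pM$ is acyclic on $U$, then $F_p(u_*u^*M)$ is acyclic. Indeed, a \v{C}ech complex reduces this to the complement of a principal divisor. There it is immediate from Saito's formula for the Hodge filtration of a localization in terms of the $V$-filtration \cite[3.2.3]{Sai88}.
\item For a projective morphism $f\colon\widetilde Y\to Y$ of smooth varieties, $f_*$ is computed by the direct image of filtered $D$-modules \cite[2.14, 4.3]{Sai90}. If $f$ is also birational, then $\Q^H_Y$ is a direct summand of $f_*\Q^H_{\widetilde Y}$. By the projection formula, $M$ is then a direct summand of $f_*f^*M$.
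\end{enumerate}
\end{rem}

\begin{rem}[The Hodge filtration on local cohomology]\label{hodgelc}
Let $i\colon X\to Y$ be the inclusion of a proper closed subset. The complex of $D$-modules underlying $i_*i^!\Q^H_Y[n]$ is $R\Gamma_X(\OO_Y)$, so each $\HH^j_X(\OO_Y)$ carries a Hodge filtration. We need two facts from \cite{MP}. First, $F_{-1}\HH^j_X(\OO_Y)=0$ for all $j$. Second, if $j\geq2$ is the largest index with $\HH^j_X(\OO_Y)\neq0$, then the filtration on this module is generated at level $n$; in particular, $F_n\HH^j_X(\OO_Y)\neq0$. (The generators in level $p$ are computed on a log resolution by the sheaf $\Omega^{n-p}(\log E)$, which is zero for $p>n$.)
\end{rem}

The next lemma says that $N$ consecutive Hodge levels are annihilated, in the derived sense, by an $N$th symbolic power.

\begin{lem}\label{thickness}
Let $M\in D^b\MHM(Y)$, let $Z\subsetneq Y$ be closed, and let $N\geq1$. Suppose that, for every $q$, we have $F_{p-N}\HH^q(M)=0$ and $F_p\HH^q(M)$ is supported on $Z$. Then for $x\in Z$ and every $j$, the inclusion of $F_p\HH^j(M)_x$ in $\HH^j(M)_x$ factors $\OO_{Y,x}$-linearly through the natural map
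\[\Ext^j_{\OO_{Y,x}}\big(\OO_{Y,x}/I_Z^{(N)},M_x\big)\longrightarrow\HH^j(M)_x.\]
\end{lem}

\begin{proof}
By Remark \ref{facts}(3), the morphism $R\Gamma_ZM\to M$ is a quasi-isomorphism on $F_p$ and on $F_{p-N}$. We may therefore assume that $M$ is supported on $Z$. We may also shrink $Y$ so that it has \'etale coordinates. Passing to right $D$-modules then only shifts all filtrations by $n$, and we use right modules in this proof.

Choose a projective birational morphism $f\colon\widetilde Y\to Y$, with $\widetilde Y$ smooth, such that $E=f^{-1}(Z)_{\rm red}$ is a divisor. Represent $f^*M$ by a bounded complex $L^\bullet$ of Hodge modules supported on $E$. The filtered complex underlying $f_*f^*M$ is $Rf_*S$, where $S$ is the total complex of the relative Spencer complexes of the $L^q$. Its terms are sums of sheaves
\[L^q\otimes\textstyle\bigwedge^aT_{\widetilde Y}\otimes\partial^\beta,\]
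with $\partial^\beta$ a monomial in the partial derivatives on $Y$. The $k$th step of the filtration on such a summand is given by $F_{k-a-|\beta|}L^q$. A function $g$ on $Y$ acts by
\[(l\otimes\theta\otimes\partial^\beta)\,g=\sum_{\gamma\leq\beta}\binom\beta\gamma\,l\,f^*(\partial^\gamma g)\otimes\theta\otimes\partial^{\beta-\gamma}.\]
If $g\in I_Z^{(N)}$ and $|\gamma|<N$, then $f^*(\partial^\gamma g)$ vanishes to order at least $N-|\gamma|$ along $E$, so it lies in $I_E^{N-|\gamma|}$. By Remark \ref{facts}(2), it follows that $g$ maps $F_pS$ into $F_{p-N}S$. Hence $C=Rf_*(F_pS/F_{p-N}S)$ is represented by a complex of $\OO_Y/I_Z^{(N)}$-modules.

By hypothesis, $F_pM\cong F_pM/F_{p-N}M$, and this is a direct summand of $C$ by Remark \ref{facts}(4). So $F_pM\to M$ factors through $C$ in the derived category of $\OO_Y$-modules. On stalks, it then factors through $R\Hom(\OO_{Y,x}/I_Z^{(N)},M_x)$ by adjunction. Now take cohomology.
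\end{proof}

For the rest of the section, let $O=\C\{y_1,\ldots,y_n\}$ be the ring of convergent power series and let $D=O\langle\partial_1,\ldots,\partial_n\rangle$. Fix $0\leq r\leq n$, and set
\[\yy=(y_1,\ldots,y_r)O,\qquad O'=\C\{y_{r+1},\ldots,y_n\}.\]

\begin{rem}[Kashiwara's equivalence]\label{kashiwara}
For a $D$-module $L$, let $L_0$ be the annihilator of $\yy$ in $L$. The $\yy$-power torsion submodule of $L$ is the direct sum of $O'$-modules $\bigoplus_{\alpha\in\mathbb N^r}\partial^\alpha L_0$, and each $\partial^\alpha$ is injective on $L_0$. The functor $L\mapsto L_0$ is exact on $\yy$-power torsion $D$-modules.
\end{rem}

\begin{lem}\label{transfer}
Let $J$ be a complex of $D$-modules and $I$ an ideal of $O$. Let $\psi\colon O/I\to J^j$ be an $O'$-linear map whose values are cocycles killed by $\yy$. Suppose that $\psi$ vanishes on $\yy^\ell(O/I)$ for some $\ell$, and that some value of $\psi$ is nonzero in $H^j(J)$. Then $J^j$ contains a cocycle that is killed by $I$ and is nonzero in $H^j(J)$.
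\end{lem}

\begin{proof}
Consider the finite sum
\[w=\sum_{\alpha\in\mathbb N^r}\frac{(-1)^{|\alpha|}}{\alpha!}\,\partial^\alpha\psi(y^\alpha).\]
It is a cocycle. Since $O=O'[y_1,\ldots,y_r]+\yy^\ell$, some $\psi(y^\alpha)$ is nonzero in $H^j(J)$. Remark \ref{kashiwara}, applied to $H^j(J)$, shows that $w$ is nonzero there too.

Let $\pr$ be the projection of $\bigoplus_\alpha\partial^\alpha(J^j)_0$ onto the summand with $\alpha=0$. For $b\in(J^j)_0$, the element $\pr(y^\alpha\partial^\beta b)$ equals $(-1)^{|\alpha|}\alpha!\,b$ if $\alpha=\beta$, and is zero otherwise. Thus $\pr(gw)=\psi(g)$ for all $g\in O$. If $f\in I$, then $\pr(y^\alpha fw)=\psi(y^\alpha f)=0$ for all $\alpha$, and so $fw=0$.
\end{proof}

\section{More Preliminaries}\label{prelim}

\begin{hypothesis}\label{hyp}
Let $Y$ be a smooth irreducible complex variety of dimension $n$ with an \'etale map to $\mathbb A^n$. Let $X\subsetneq Y$ be a closed subscheme with ideal $I$. Fix integers $c\geq2$ and $1\leq h\leq n$ such that $\pd_{\OO_{Y,z}}\OO_{X,z}\leq c$ for all $z\in X$, and every irreducible component of $X$ has codimension at most $h$. Set $m=\min\{c-1,h\}$, and fix an integer $N\geq1$.
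\end{hypothesis}

The \'etale map identifies an analytic neighborhood of each point of $Y$ with an open subset of $\C^n$.

\begin{defn}[The invariant $\mu$]\label{mu}
Assume Hypothesis \ref{hyp}. For $z\in X$ and $v_1,\ldots,v_s\in\C^n$, let $A(z;v_1,\ldots,v_s)$ be the quotient of $\C\{t_1,\ldots,t_s\}$ by the pullback of $I$ along $t\mapsto z+\sum t_iv_i$. For $1\leq s\leq m$, set
\begin{align*}
\nu(z;v_1,\ldots,v_s)&=\dim_\C A(z;v_1,\ldots,v_s)/(t_s^N),\\
\mu_s(z)&=\min_{v_1,\ldots,v_s}\min\{\nu(z;v_1,\ldots,v_s),\,N^s\},
\end{align*}
and let $\mu(z)=\sum_{s=1}^m(\mu_s(z)-1)$. Thus $0\leq\mu(z)\leq\sum_{s=1}^m(N^s-1)$.
\end{defn}

For example, $\mu_1(z)$ is the smaller of $N$ and the order of $I$ at $z$.

\begin{lem}\label{semicont}
Each $\mu_s$ is upper semicontinuous on $X$ in the Zariski topology. For fixed $z$, the minimum defining $\mu_s(z)$ is attained by general $v_1,\ldots,v_s$.
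\end{lem}

\begin{proof}
By Nakayama's lemma, $\min\{\nu,N^s\}$ does not change if we further divide by the ideal $(t_1,\ldots,t_s)^{N^s}$. The dimension of this quotient is the corank of a matrix whose entries are regular functions of $(z,v_1,\ldots,v_s)$. So $\min\{\nu,N^s\}$ is upper semicontinuous in all of these variables, and both statements follow.
\end{proof}

In the next two lemmas, $O=\C\{y_1,\ldots,y_n\}$ and $O_s=\C\{y_{s+1},\ldots,y_n\}$, and $\pi_s\colon\C^n\to\C^{n-s}$ forgets the first $s$ coordinates. Statements about points refer to points near the origin.

\begin{lem}\label{collapse}
Let $X$ be an analytic germ at the origin with local ring $B=O/I$. For $z\in X$, let $e_s(z)$ be the length at $z$ of the fiber of $\pi_s|_X$ through $z$. Suppose that $e=e_s(0)$ is finite.
\begin{enumerate}
\item[\textup{(1)}] The $O_s$-module $B$ is generated by $e$ elements, and $e_s(z)\leq e$ for all $z\in X$.
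\end{enumerate}
Suppose, in addition, that $e_s$ is constant on a closed analytic germ $Z\subseteq X$ through the origin, and set $\overline Z=\pi_s(Z)$. Then:
\begin{enumerate}
\item[\textup{(2)}] Each $z\in Z$ is the only point of $X$ in its fiber.
\item[\textup{(3)}] There are $b_1,\ldots,b_s\in O_s$ such that $y_i-b_i\in I_Z$, and some power of the ideal $(y_1-b_1,\ldots,y_s-b_s)$ maps $B$ into $I_{\overline Z}B$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\pi_s|_X$ is finite on suitable neighborhoods \cite{GR}, and $\mathcal B=\pi_{s*}\OO_X$ is generated there by $e$ sections. The fiber of $\mathcal B$ at a point has dimension $\sum e_s(z)$, summed over the points $z$ above it. This proves (1) and (2).

It also shows that $\mathcal B$ has constant fiber dimension $e$ on the reduced space $\overline Z$, so its restriction to $\overline Z$ is free. Let $b_i$ be a lift to $O_s$ of $1/e$ times the trace of $y_i$ on this free module. By (2), $b_i(\pi_s(z))=y_i(z)$ for $z\in Z$. Again by (2), $B/I_{\overline Z}B$ is supported on $Z$, so each $y_i-b_i$ is nilpotent on it.
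\end{proof}

\begin{lem}\label{division}
Let $\delta\in O$ be a Weierstrass polynomial in $y_1$ of degree $a>0$, and let $V$ be an analytic germ through the origin with $\delta\in I_V^{(a)}$. Let $Q\colon O\to O$ be the $O_1$-linear map sending $f$ to its quotient in Weierstrass division by $\delta$. Then $y_1-b\in I_V$ for some $b\in O_1$, and
\[Q\big(I_V^{(a+N)}\big)\subseteq I_V^{(N)}\quad\text{for all }N\geq1.\]
\end{lem}

\begin{proof}
On the line through $z\in V$ in the direction $y_1$, the polynomial $\delta$ equals $(y_1-y_1(z))^a$. So we may take $-ab$ to be the coefficient of $y_1^{a-1}$ in $\delta$. Moreover, the initial form of $\delta$ at $z$ has degree $a$ and is monic in $y_1-y_1(z)$.

Write $f=q\delta+\rho$, where $\rho$ has degree less than $a$ in $y_1$. The initial form of $q\delta$ at $z$ has degree at least $a$ in $y_1$, so it cannot cancel against a homogeneous component of $\rho$. Therefore $\ord_zq+a\geq\ord_zf$.
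\end{proof}

\section{Proof of the Main Theorem}\label{proofmain}

Where $\mu$ is constant, the following lemma lets us discard some of the variables. In those that remain, $I$ either behaves as if it had order $N$, or its quotient has projective dimension at most one.

\begin{keylemma}\label{key}
Assume \textup{Hypothesis \ref{hyp}}. Let $Z\subseteq X$ be a closed subset on which $\mu$ is constant, let $x\in Z$, let $O$ be the analytic local ring of $Y$ at $x$, and let $B=O/IO$. There are coordinates $y_1,\ldots,y_n$ centered at $x$ and an integer $r\geq0$ with the following properties.

The ideal $\yy=(y_1,\ldots,y_r)$ is contained in $I_ZO$. Moreover, if $O'=\C\{y_{r+1},\ldots,y_n\}$ and $Z'$ denotes the germ $Z$ viewed in $\{y_1=\cdots=y_r=0\}$, then one of the following holds.
\begin{enumerate}
\item[\textup{(a)}] There is a surjective $O'$-linear map $\Lambda\colon B\to O'/I_{Z'}^{(N)}$ that vanishes on $\yy^\ell B$ for some $\ell$.
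\item[\textup{(b)}] The $O'$-module $B$ is finitely generated, $\pd_{O'}B\leq1$, and $\yy^\ell B\subseteq I_{Z'}B$ for some $\ell$.
\end{enumerate}
\end{keylemma}

\begin{proof}
All points considered are near $x$. By Lemma \ref{semicont}, each $\mu_s$ is constant on $Z$ near $x$. Choose linearly independent vectors $v_1,\ldots,v_m$ such that $v_1,\ldots,v_s$ attain the minimum defining $\mu_s(x)$ for every $s$. Take linear coordinates centered at $x$ in which these are the first $m$ coordinate vectors. In the notation of Lemma \ref{collapse}, we have $e_s(z)=\dim_\C A(z;v_1,\ldots,v_s)$.

Call $s$ \emph{good} if $e_s(x)\leq N^s$ and $e_s$ is constant on $Z$. Since $e_0=1$, the integer $0$ is good. We will show that if $1\leq s\leq m$ and $s-1$ is good, then either $s$ is good or (a) holds. After that we treat the case in which $m$ is good.

\smallskip
\noindent\emph{Step 1: orders of minors.} Suppose that $s-1$ is good. Write $e=e_{s-1}(x)$, $\pi=\pi_{s-1}$ and $\overline Z=\pi(Z)$. Present the $O_{s-1}$-module $B$ as the cokernel of a matrix $\varphi$ with $e$ rows. Let $I_i(\varphi)$ be its ideal of $i\times i$ minors, with $I_0(\varphi)=(1)$.

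Let $z\in Z$ and $w\in\C^n$. By Lemma \ref{collapse}(2), the $\C\{t\}$-module $A(z;v_1,\ldots,v_{s-1},w)$ is the cokernel of the restriction of $\varphi$ to the line $t\mapsto\pi(z)+t\pi(w)$. Write it as $\bigoplus_{i=1}^e\C\{t\}/(t^{a_i})$, where $0\leq a_1\leq\cdots\leq a_e\leq\infty$. The order of $I_i(\varphi)$ along the line is $a_1+\cdots+a_i$, and
\begin{equation}\label{smith}
\nu(z;v_1,\ldots,v_{s-1},w)=\sum_{i=1}^e\min\{a_i,N\}=\min_{0\leq i\leq e}\big(a_1+\cdots+a_i+(e-i)N\big).
\end{equation}
This number is at most $eN\leq N^s$. Hence $\kappa:=\mu_s(x)$ equals $\nu(x;v_1,\ldots,v_s)$. Since $\mu_s(z)=\kappa$, the number \eqref{smith} is at least $\kappa$ for all $z\in Z$ and all $w$. Taking $w$ general, we obtain
\begin{equation}\label{orders}
\ord_{\pi(z)}I_i(\varphi)\geq\kappa-(e-i)N\qquad(z\in Z,\ 0\leq i\leq e).
\end{equation}
From now on, $a_1\leq\cdots\leq a_e$ denote the exponents for $z=x$ and $w=v_s$.

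\smallskip
\noindent\emph{Step 2: the case $a_e\leq N$.} Here $e_s(x)=\sum a_i=\kappa\leq N^s$. For $z\in Z$, Lemma \ref{collapse}(1) gives
\[\kappa\leq\nu(z;v_1,\ldots,v_s)\leq e_s(z)\leq e_s(x)=\kappa.\]
So $s$ is good.

\smallskip
\noindent\emph{Step 3: the case $a_e>N$.} Let $i<e$ be the number of exponents that are at most $N$, and set $a=a_1+\cdots+a_i$. Then $a=\kappa-(e-i)N$. Some $i\times i$ minor $\delta$ of $\varphi$ has order exactly $a$ along the $y_s$-axis. By \eqref{orders},
\[\delta\in I_{\overline Z}^{(a)}\qquad\text{and}\qquad I_{i+1}(\varphi)\subseteq I_{\overline Z}^{(a+N)}.\]
Border the submatrix defining $\delta$ by one more row of $\varphi$ and by a variable column. The resulting determinant is a linear form $\lambda\colon O_{s-1}^e\to O_{s-1}$. It takes the value $\pm\delta$ on a basis vector, and it maps every column of $\varphi$ into $I_{i+1}(\varphi)$. So it induces an $O_{s-1}$-linear map
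\[\overline\lambda\colon B\longrightarrow O_{s-1}/I_{\overline Z}^{(a+N)}\]
whose image contains $\delta$. By Lemma \ref{collapse}(3), after replacing $y_k$ by $y_k-b_k$ for $k<s$, these coordinates vanish on $Z$, and a power of the ideal they generate maps $B$ into $I_{\overline Z}B$.

If $a=0$, then $\delta$ is a unit, and (a) holds with $r=s-1$ and $\Lambda=\overline\lambda$.

If $a>0$, multiply $\lambda$ and $\delta$ by a unit to make $\delta$ a Weierstrass polynomial in $y_s$. Apply Lemma \ref{division} in the ring $O_{s-1}$, with $V=\overline Z$. It gives $b\in O_s$ with $y_s-b\in I_{\overline Z}$, and an $O_s$-linear map $Q$. Define $\Lambda$ to be the composite
\[B\xrightarrow{\ \overline\lambda\ }O_{s-1}/I_{\overline Z}^{(a+N)}\xrightarrow{\ Q\ }O_{s-1}/I_{\overline Z}^{(N)}\xrightarrow{\ y_s\mapsto b\ }O_s/I_{Z'}^{(N)}.\]
It is $O_s$-linear, and it is surjective because $Q(\delta)=1$. Replace $y_s$ by $y_s-b$, and take $r=s$. A power of $\yy$ maps $B$ into $I_{\overline Z}^{a+N}B$, which $\overline\lambda$ kills. Thus (a) holds.

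\smallskip
\noindent\emph{Step 4: the case in which $m$ is good.} Take $r=m$, and change coordinates as in Lemma \ref{collapse}(3). Then $B$ is finite over $O'$, and $\yy^\ell B\subseteq I_{Z'}B$ for some $\ell$.

If $m=c-1$, then $\operatorname{depth}B\geq n-c$ and $\dim O'=n-c+1$. The Auslander-Buchsbaum formula gives $\pd_{O'}B\leq1$, which is (b).

If $m=h$, then $\dim B\geq n-h=\dim O'$, so $B$ has positive rank over $O'$. The trace of the algebra $B\otimes_{O'}\operatorname{Frac}(O')$ maps $B$ into the normal ring $O'$. It sends $1$ to the rank, which is a unit. Reducing the trace modulo $I_{Z'}^{(N)}$ gives (a).
\end{proof}

\begin{lem}\label{lifting}
In the situation of \textup{Key Lemma \ref{key}}, let $M$ be a bounded complex of modules over $D=O\langle\partial_1,\ldots,\partial_n\rangle$. Suppose that some $\eta\in\Ext^j_O(O/I_Z^{(N)}O,M)$ is killed by $I_Z$ and has nonzero image in $H^j(M)$. Then $\Ext^j_O(B,M)\neq0$.
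\end{lem}

\begin{proof}
Let $J$ be an injective resolution of $M$ over $D$. Since $D$ is flat over $O$, the terms of $J$ are injective $O$-modules. It suffices to find a cocycle in $J^j$ that is killed by $I$ and is nonzero in $H^j(J)$. We do so by constructing a map $\psi$ as in Lemma \ref{transfer}, using the coordinates of the Key Lemma. Represent $\eta$ by a cocycle $w\in J^j$ killed by $I_Z^{(N)}O$.

Suppose that (a) holds. Since $\yy^Nw=0$, we may apply Remark \ref{kashiwara} to the $D$-module of cocycles and write $w=\sum\partial^\alpha w_\alpha$, where each $w_\alpha$ is a cocycle killed by $\yy$. The decomposition is $O'$-linear, and $I_{Z'}^{(N)}\subseteq I_Z^{(N)}O$, so each $w_\alpha$ is killed by $I_{Z'}^{(N)}$. Some $w_\alpha$ is nonzero in $H^j(J)$. Take $\psi(g)=\Lambda(g)w_\alpha$.

Suppose that (b) holds. Let $G\subseteq J$ be the $I_Z$-power torsion subcomplex. It is a complex of $\yy$-power torsion $D$-modules that are injective over $O$. Therefore $G_0=\Hom_O(O/\yy,G)$ is a complex of injective $O'$-modules, and $H^j(G_0)=H^j(G)_0$ by Remark \ref{kashiwara}.

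The image $\eta'$ of $\eta$ in $H^j(G)$ is killed by $I_Z$, hence by $I$ and by $\yy$. So $g\mapsto g\eta'$ defines an $O'$-linear map $B\to H^j(G_0)$. The obstruction to lifting it to the cocycles of $G_0$ lies in
\[\Ext^1_{O'}\big(B,\,d(G_0^{j-1})\big)\cong\Ext^2_{O'}\big(B,\,\ker(d|_{G_0^{j-1}})\big)=0.\]
Let $\psi$ be a lift. Then $\psi(1)$ is nonzero in $H^j(J)$. The finitely generated $O'$-module $\psi(B)$ is killed by a power of $I_{Z'}$, so by (b), $\psi$ vanishes on $\yy^\ell B$ for large $\ell$.
\end{proof}

\begin{main}\label{main}
Let $R$ be a smooth complex algebra, and let $I$ be a nonzero proper ideal of big height $h$ with $\pd R/I\leq c$, where $c\geq2$. Set $m=\min\{c-1,h\}$. For all integers $p\geq0$ and $N\geq1$,
\[F_pH^j_I(R)=0\quad\text{if}\quad j>c+(c-1)\Big(\sum_{s=1}^m(N^s-1)+\Big\lfloor\frac pN\Big\rfloor\Big).\]
In particular, for $p\geq1$ we have $F_pH^j_I(R)=0$ if $j>4(c-1)\,p^{m/(m+1)}$.
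\end{main}

\begin{proof}
The statement is local, and it only becomes weaker when $h$ increases. So we may assume Hypothesis \ref{hyp}. Let $K=R\Gamma_X(\OO_Y)$, viewed in $D^b\MHM(Y)$, and write $\HH^j$ for its cohomology modules. We prove the following for all integers $t,a\geq-1$, by induction on $t+a$:
\begin{equation}\label{claim}
\big(F_{(a+1)N-1}\HH^j\big)_x=0\quad\text{if }x\in X,\ \ \mu(x)\leq t,\ \text{ and }\ j>c+(c-1)(t+a).
\end{equation}
If $t=-1$, there is no such $x$. If $a=-1$, the claim holds by Remark \ref{hodgelc}.

Let $t,a\geq0$. Remove from $Y$ the closed set $\{x\in X:\mu(x)>t\}$; then $Z=\{x\in X:\mu(x)=t\}$ is closed. Set
\[k=(a+1)N-1,\qquad j_0=c+(c-1)(t+a-1)\geq1,\qquad M=\tau_{>j_0}K.\]
By \eqref{claim} for $(t,a-1)$, we have $F_{k-N}\HH^q(M)=0$ for all $q$. By \eqref{claim} for $(t-1,a)$, every $F_k\HH^q(M)$ is supported on $Z$.

Suppose that $F_k\HH^j\neq0$ for some $j>j_0+c-1$. This coherent sheaf is supported on $Z$, so at some $x\in Z$ its stalk has a nonzero element killed by $I_Z$. By Lemma \ref{thickness}, this element is the image of a class in $\Ext^j(\OO_{Y,x}/I_Z^{(N)},M_x)$ that is killed by $I_Z$. Now extend scalars along the faithfully flat map from $\OO_{Y,x}$ to the analytic local ring $O$, keeping the names $K$ and $M$. Lemma \ref{lifting} shows that $\Ext^j_O(B,M)\neq0$, where $B=O/IO$.

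On the other hand, there is an exact sequence
\[\Ext^j_O(B,K)\longrightarrow\Ext^j_O(B,M)\longrightarrow\Ext^{j+1}_O(B,\tau_{\leq j_0}K).\]
The left term equals $\Ext^j_O(B,O)$, which is zero because $j>c\geq\pd B$. The right term is zero because $j+1>j_0+c$. This contradiction proves \eqref{claim}.

Taking $t=\sum_{s=1}^m(N^s-1)$ and $a=\lfloor p/N\rfloor$ gives the first assertion. For the second, let $N=\lfloor p^{1/(m+1)}\rfloor$ and $\theta=p^{m/(m+1)}$. Then $\sum_{s=1}^m(N^s-1)\leq2N^m-2\leq2\theta-2$ and $p/N\leq2\theta$. Finally, $c+(c-1)(4\theta-2)\leq4(c-1)\theta$, since $c\geq2$.
\end{proof}

\section{Proof of the Main Theorem on Cohomological Dimension}\label{proofcd}

\begin{maincd}\label{cdthm}
Let $R$ be a regular ring of dimension $n$, essentially of finite type over a field of characteristic zero. Let $I$ be a nonzero proper ideal of big height $h$ with $\pd R/I\leq c$, where $c\geq2$, and set $m=\min\{c-1,h\}$. Then
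\[\cd(I)\leq4(c-1)\,n^{m/(m+1)}.\]
In particular, if $I$ is Cohen-Macaulay of height $c$, then $\cd(I)\leq4(c-1)\,n^{1-1/c}$.
\end{maincd}

\begin{proof}
The bound increases with $n$ and with $h$, so we may assume that $R$ is local. Enlarge the ground field inside $R$ by lifting a transcendence basis of the residue field. Then $R$ is the localization, at a maximal ideal, of a smooth $n$-dimensional algebra. After inverting one element, the hypotheses on $I$ hold in that algebra.

Projective dimension, big height and $\cd$ are unchanged by extension of the ground field. So we may descend to a finitely generated field and embed it in $\C$. Thus we may assume that $R$ is a smooth complex algebra of dimension $n$.

Let $j=\cd(I)$; we may assume that $j\geq2$. By Remark \ref{hodgelc}, $F_nH^j_I(R)\neq0$. Now apply Main Theorem \ref{main} with $p=n$. If $I$ is Cohen-Macaulay of height $c$, then $\pd R/I=h=c$, so $m=c-1$.
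\end{proof}

The cone over a Cohen-Macaulay projective scheme need not be Cohen-Macaulay at its vertex. The following lemma handles that point. It is a variant of the inductive step used in \cite{Fal,HL}.

\begin{lem}\label{vertex}
Let $R$ be a complex polynomial ring with homogeneous maximal ideal $\m$, and let $I$ be a homogeneous ideal of height $c$. Suppose that $\beta\geq1$ and that $H^q_I(R)$ is supported only at $\m$ for all $q>\beta$. Then $\cd(I)\leq\beta+c-1$.
\end{lem}

\begin{proof}
Suppose that $j=\cd(I)>\beta$. Let $K=R\Gamma_I(R)$, $M=\tau_{>\beta}K$ and $L=H^c_I(R)$. Each cohomology module of $M$ is a finite direct sum of copies of $E=E_R(\C)$ \cite[Theorem 3.4]{Lyu}.

We have $L\otimes^{\mathbf L}E\cong R\Gamma_\m(L)[\dim R]$. The module $H^i_\m(L)$ is zero for $i>\dim R/I$, and is nonzero for $i=\dim R/I$ \cite[(4.4)]{Lyu}. So the highest cohomology of $L\otimes^{\mathbf L}E$ lies in degree $-c$, and that of $L\otimes^{\mathbf L}M$ lies in degree $j-c$.

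However, $L\otimes^{\mathbf L}K\cong L$, and $L\otimes^{\mathbf L}\tau_{\leq\beta}K$ has no cohomology above degree $\beta$. Thus $L\otimes^{\mathbf L}M$ has none above degree $\beta-1$, and $j-c\leq\beta-1$.
\end{proof}

\begin{cor}\label{barth}
Let $X\subseteq\PP^n_\C$ be a Cohen-Macaulay closed subscheme of pure codimension $c\geq2$. Then $H^i(\PP^n,\C)\to H^i(X,\C)$ is an isomorphism for $i\leq n-5c\,n^{1-1/c}$.
\end{cor}

\begin{proof}
Let $I\subseteq R=\C[x_0,\ldots,x_n]$ be the ideal of $X$, and set $\beta=\lfloor4(c-1)n^{1-1/c}\rfloor$. Theorem \ref{cdthm}, applied on the standard affine charts of $\PP^n$, shows that $H^q_I(R)$ is supported only at $\m$ for $q>\beta$. By Lemma \ref{vertex}, $\cd(I)\leq\beta+c-1$.

Hence coherent sheaves on $U=\PP^n\setminus X$ have no cohomology above degree $\beta+c-2$. By the Hodge-de Rham spectral sequence, $H^k(U,\C)=0$ for $k>n+\beta+c-2$. Lefschetz duality then gives $H^i(\PP^n,X;\C)=0$ for $i\leq n-\beta-c+1$. So the restriction map is an isomorphism for $i\leq n-\beta-c$, and $\beta+c\leq5c\,n^{1-1/c}$.
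\end{proof}

\begin{rem}[Sharpness]
Let $\Phi_c(n)$ be the largest value of $\cd(I)$ among Cohen-Macaulay ideals of height $c\geq2$ in $\C[x_1,\ldots,x_n]$. Witt's theorem \cite{Witt} and Theorem \ref{cdthm} give
\[(c-1)\sqrt n-O_c(1)\ \leq\ \Phi_c(n)\ \leq\ 4(c-1)\,n^{1-1/c}.\]
In particular, $\Phi_2(n)$ has order $\sqrt n$. For $c\geq3$, the exponent $1-1/c$ comes from the range of $\mu_{c-1}$, which may be as large as $N^{c-1}$. If Key Lemma \ref{key} held for a semicontinuous invariant taking only $O_c(N)$ values, the same argument would show that maximal minors have the largest possible order of growth in every height. We do not know whether this is so.
\end{rem}

\end{document}
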